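\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\CC}{\mathsf{CC}^0}
\newcommand{\wh}{\widehat}

\title{Fourier growth and pseudorandom bits\\ for polynomials modulo any integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the following about low-degree polynomials on Boolean inputs.
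\begin{enumerate}
\item If $f$ has degree $d$ over $\F_2$, the absolute values of the level-$k$ Fourier coefficients of $(-1)^f$ sum to at most $2^{dk}$. This proves a conjecture of Chattopadhyay, Hatami, Hosseini, and Lovett (2018) that was open for every $d\ge3$. For polynomials modulo an arbitrary integer $m$ we obtain the bound $2^{c_m dk}$.

\item There is an explicit pseudorandom generator for degree-$d$ polynomials modulo $m$ on $n$ bits with seed length $c_{m,d}\log(n/\eps)$, which is optimal for fixed $m$ and $d$. Hence there is one for $\CC[p]$ circuits of any size. For $d\ge2$ and $\eps=1/n$, earlier generators needed seed length at least $\log^2 n$ for odd prime $m$, and $2^{c\sqrt{\log n}}$ for $m=6$.
\end{enumerate}
The generator adds noise to a small-bias string and then derandomizes the noise algebraically, an idea that Lee and Viola introduced for read-once group programs. The bounds in (1) let us apply it to tests that are not read-once.
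\end{abstract}

\section{Introduction}

Low-degree polynomials are among the basic tests in unconditional derandomization. This paper studies polynomials $f\colon\zo^n\to\Z_m$, whose inputs are bits and whose arithmetic is modulo $m$. We begin with the two notions that our results concern. Below, $U$ is uniform over the domain at hand, logarithms are base $2$, and $e(y):=e^{2\pi iy}$. The letter $c$ stands for a positive constant that may change between occurrences and depends only on its subscripts.

\begin{definition}[Fourier growth]
For $F\colon\zo^n\to\C$ and $S\subseteq[n]$ let $\wh F(S):=\E[F(U)(-1)^{\sum_{i\in S}U_i}]$. The \emph{level-$k$ Fourier growth} of $F$ is $L_{1,k}(F):=\sum_{|S|=k}|\wh F(S)|$.
\end{definition}

\begin{definition}[Generators]
A map $P\colon\zo^s\to\zo^n$ is a \emph{pseudorandom generator (PRG)} with seed length $s$ and error $\eps$ for a class of tests if $f(P(U))$ is within statistical distance $\eps$ of $f(U)$ for each test $f$. It is \emph{explicit} if it runs in time polynomial in $n$ and $s$.
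\end{definition}

\paragraph{Fourier growth of polynomials.}
Bounds of the form $L_{1,k}\le b^k$ lead to generators \cite{RSV13,CHHL18,FK18}. Chattopadhyay, Hatami, Hosseini, and Lovett \cite{CHHL18} proved that $L_{1,k}((-1)^f)\le(k2^{3d})^k$ when $f$ has degree $d$ over $\F_2$. They conjectured that the factor $k^k$ can be removed, so that the bound becomes $c_d^k$ with $c_d=2^{O(d)}$ (\cite[Open Problem 1.7]{CHHL18}; see also \cite[Conjecture 1]{BSVZ24}).

Becker, Slote, Volberg, and Zhang \cite{BSVZ24} published a proof for $d=2$, with the sharp base $1+\sqrt2$, and explained why the available arguments stop at $d=3$. Bounds for structured polynomials appear in \cite{BIJ21}. Recently Chattopadhyay, Hatami, Lee, Lovett, Tal, and Viola \cite{CHL26} bounded the \emph{signed} sum of the level-$k$ coefficients by $(cd)^k$, which resolves a conjecture from \cite{CGL21}. The signed sum allows cancellation, so their result leaves the conjecture on $L_{1,k}$ open.

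\paragraph{PRGs for $\CC[p]$ and for polynomials on bits.}
When the inputs range over all of $\F_p$, constant-degree polynomials have generators with seed length $c\log(n/\eps)$ \cite{BV10,Lov09,Vio09}. For odd $p$ these generators do not output bits. Bits are what is needed for $\CC[p]$, the class of constant-depth circuits made of unbounded fan-in $\mathrm{MOD}_p$ gates. Lovett, Mukhopadhyay, and Shpilka \cite{LMS13} fooled this class with seed length $c\log n$ for constant $\eps$, but with a much worse dependence on $\eps$. The generators of \cite{CHL26}, and a refinement by Cohen (see \cite{CHL26,CG26}), have polynomial dependence on the degree. For constant degree their seed length is still at least $\log n\log(1/\eps)$.

Optimal seed length was known for $d=1$. It was obtained for prime powers $m$ in \cite{LRTV09,MZ09}, and recently for all $m$ by Krak \cite{Kra26}. For $d\ge2$ and moduli such as $6$, the best generators we know of are those for a symmetric function of ANDs, with seed length $2^{c\sqrt{\log n}}$ \cite{LVW93,Vio07,ST18}.

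\paragraph{Derandomized noise.}
Many generators start by showing that a small-bias string plus noise fools the test, and then recurse on the noise \cite{AW89,GMR12,HLV18,FK18}. Lee and Viola \cite{LV25} found a way to stop after one round for read-once programs over $p$-groups. They observed that the noise is a low-degree function of uniform elements of $\F_p$, so it can be produced by the generator of \cite{Vio09}. They rely on the read-once property to show that small bias plus noise fools the test, and in this way they go around the lack of bit generators for general polynomials.

\subsection{Our results}

We first prove the conjecture of \cite{CHHL18}. In fact we bound all the levels together.

\begin{theorem}\label{thm:f2}
Let $f\colon\F_2^n\to\F_2$ have degree at most $d\ge1$. Let $F=(-1)^f$ and $\rho_d:=2^{1/2^{d-1}}-1$. Then
\[
 \sum_{S\subseteq[n]}\rho_d^{|S|}\,|\wh F(S)|\le1 .
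\]
In particular, $L_{1,k}(F)\le\rho_d^{-k}\le2^{dk}$ for every $k$.
\end{theorem}

For $d=2$ we recover the sharp base $1/\rho_2=1+\sqrt2$. Because the right-hand side is exactly $1$, we also obtain the Fourier entropy--influence conjecture of Friedgut and Kalai \cite{FK96} for functions of bounded $\F_2$-degree.

\begin{corollary}
For $F$ as in Theorem~\ref{thm:f2},
\[
 \sum_S\wh F(S)^2\log\frac1{\wh F(S)^2}\le2d\sum_S|S|\,\wh F(S)^2 .
\]
\end{corollary}

\begin{proof}
Sum over the sets $S$ with $\wh F(S)\ne0$. Parseval's identity and Jensen's inequality give
\[
 \sum_S\wh F(S)^2\log\frac{\rho_d^{|S|}}{|\wh F(S)|}\le\log\sum_S\rho_d^{|S|}|\wh F(S)|\le0 .
\]
Now rearrange and use $\log(1/\rho_d)\le d$.
\end{proof}

A bound of the conjectured form holds for every modulus.

\begin{theorem}\label{thm:modm}
Let $f\colon\zo^n\to\Z_m$ be a polynomial of degree at most $d\ge1$, and let $F=e(f/m)$. Then $\sum_S2^{-c_md|S|}|\wh F(S)|\le1$. In particular, $L_{1,k}(F)\le2^{c_mdk}$ for every $k$.
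\end{theorem}

\paragraph{Generators.}
Combining these bounds with derandomized noise gives our generator.

\begin{theorem}\label{thm:prg}
Fix $m\ge2$, and let $\nu$ be the number of distinct primes dividing $m$. For all $d\ge1$, $n\ge2$, and $\eps\in(0,1/2]$, there is an explicit PRG with error $\eps$ for polynomials $f\colon\zo^n\to\Z_m$ of degree at most $d$, with seed length
\[
 c_md^{\nu+1}\log n+2^{c_md^{\nu+1}}\log(1/\eps)\;\le\;c_{m,d}\log(n/\eps).
\]
\end{theorem}

\begin{corollary}\label{cor:circuits}
There are explicit PRGs with error $\eps$ for the following tests on $n$ bits.
\begin{enumerate}
\item $\CC[p]$ circuits of depth $h$ and any size, with seed length $c_{p,h}\log(n/\eps)$. The circuits may also contain arbitrary gates of fan-in two.
\item Conjunctions of any number of degree-$d$ equations modulo $m$, with seed length $c_{m,d}\log(n/\eps)$.
\end{enumerate}
\end{corollary}

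\begin{proof}
Each gate in (1) is a polynomial over $\F_p$ of degree at most $\max\{p-1,2\}$ in its inputs. So the circuit has degree at most $\max\{p-1,2\}^h$. For (2), the indicator of $f_1=\dots=f_J=0$ is the average of $e(\sum_ja_jf_j/m)$ over $a\in\Z_m^J$. Use Theorem~\ref{thm:prg} with error $\eps/2$.
\end{proof}

\begin{remark}
For fixed $m,d$ and $2^{-n}\le\eps\le1/4$, Theorem~\ref{thm:prg} is optimal up to a constant factor. Indeed, suppose a generator has fewer than $n$ possible outputs. Then some nonzero linear form modulo a prime divisor of $m$ vanishes on all of them, and the error is at least $1/2$. Also, by the proof of (2), a generator with error $\eps$ produces every pattern on the first $k$ bits whenever $2^{-k}>2\eps$.
\end{remark}

Our generator uses noise that is close to uniform. It is natural to ask what less noise achieves, since polynomially small bias plus noise fails to fool thresholds, small space, and $\mathsf{AC}^0$ \cite{DILV24}. For polynomials we show that any constant amount suffices. A distribution over a finite abelian group is \emph{$\delta$-biased} if every nontrivial character has expectation at most $\delta$ in absolute value.

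\begin{theorem}\label{thm:noise}
For all $m,d$ and $\eta\in(0,1/2]$ there is $\gamma>0$ such that the following holds. Let $X$ be $\delta$-biased over $\zo^n$, and let $N$ be an independent string of i.i.d.\ bits with mean $\eta$. Then every $f\colon\zo^n\to\Z_m$ of degree at most $d$ satisfies
\[
 \bigl|\E[e(f(X\oplus N)/m)]-\E[e(f(U)/m)]\bigr|\le2\delta^\gamma .
\]
\end{theorem}

\paragraph{Techniques.}
As in \cite{CHHL18}, we square the Fourier sum and pass to a derivative. There, the factor $k^k$ comes from pairs of sets that intersect. We instead keep only one pair of sets for each symmetric difference, namely the heaviest. A max-convolution inequality (Lemma~\ref{lem:maxconv}) shows that this costs only a constant factor in the base. This is the main new step, and it proves Theorem~\ref{thm:f2} without using noise. We establish it one coordinate at a time, as is customary for discrete Pr\'ekopa--Leindler inequalities \cite{GMR20,BIKM25}.

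For other moduli, derivatives on $\zo^n$ need not lower the degree. Here we follow \cite{LV25} and write the noise as a function of uniform field elements, a device that goes back to \cite{LRTV09,MZ09}. In the new variables, derivatives remove one prime from the modulus. We use this to prove both Theorem~\ref{thm:modm} and Theorem~\ref{thm:prg}.

The induction behind the generator alternates between adding a prime to the modulus and changing the alphabet. Krak \cite{Kra26} uses an induction of this shape for $d=1$. To add a prime we use the argument of Viola \cite{Vio09}. To change the alphabet when $d\ge2$, we use the new Fourier bounds.

\subsection{Future directions and open problems}

Our bounds are not polynomial in $d$. We do not know whether $L_{1,k}\le d^{ck}$ over $\F_2$. For prime moduli and large degree, the generators of \cite{CHL26} have shorter seeds than ours. For $m=6$, is there a generator with seed length polynomial in $d$ and $\log n$? Finally, our tests may combine different primes only at the output, so circuits that feed $\mathrm{MOD}_2$ gates into $\mathrm{MOD}_3$ gates are not covered.

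\section{Proof of Theorem~\ref{thm:f2}}

We work over a general alphabet, since we will need this later. Let $\Sigma$ be an abelian group of order $q\ge2$, with dual group $\wh\Sigma$ written additively. The characters of $\Sigma^n$ are $\chi_\alpha(x)=\prod_i\chi_{\alpha_i}(x_i)$ for $\alpha\in\wh\Sigma^n$. Let $|\alpha|$ be the number of nonzero coordinates of $\alpha$. For $F\colon\Sigma^n\to\C$, $\rho>0$, and $z\in\Sigma^n$, put
\[
 \wh F(\alpha):=\E\bigl[F(U)\overline{\chi_\alpha(U)}\bigr],\qquad
 \|F\|_\rho:=\sum_\alpha\rho^{|\alpha|}|\wh F(\alpha)|,\qquad
 \partial_zF(x):=F(x+z)\overline{F(x)}.
\]
Note that $\|F\|_\rho$ is nondecreasing in $\rho$. The next lemma bounds this norm by the norms of the derivatives.

\begin{lemma}\label{lem:deriv}
Let $\sigma>0$ and suppose $\rho:=2\sigma+(q-1)\sigma^2\le1$. For every $F\colon\Sigma^n\to\C$ and uniform $z\in\Sigma^n$,
\[
 \|F\|_\sigma^2\le\E_z\|\partial_zF\|_\rho .
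\]
\end{lemma}

The relation between the parameters can also be written as $1+(q-1)\rho=(1+(q-1)\sigma)^2$. The following example shows that the lemma can be tight.

\begin{example}
Let $q=2$ and $F=(-1)^{x_1x_2}$. All four coefficients have magnitude $1/2$, so $\|F\|_\sigma^2=(1+\sigma)^4/4$. Up to sign, the four derivatives are the four characters. So $\E_z\|\partial_zF\|_\rho=(1+\rho)^2/4$, which is the same number.
\end{example}

We derive Lemma~\ref{lem:deriv} from an inequality about nonnegative functions.

\begin{lemma}\label{lem:maxconv}
Let $\Gamma$ be an abelian group of order $q$, and let $\sigma,\rho$ be as in Lemma~\ref{lem:deriv}. For all $a,b\colon\Gamma^n\to[0,\infty)$,
\[
 \Bigl(\sum_s\sigma^{|s|}a(s)\Bigr)\Bigl(\sum_t\sigma^{|t|}b(t)\Bigr)
 \le\sum_u\rho^{|u|}\max_{s-t=u}a(s)b(t).
\]
\end{lemma}

\begin{proof}
Let $M(u):=\max_{s-t=u}a(s)b(t)$. We use induction on $n$.

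Let $n=1$ and $B:=\sum_{u\ne0}M(u)$. Expand the left-hand side as a sum over pairs $(s,t)$. Each $u\ne0$ is the difference of two pairs that have a zero entry and of $q-2$ pairs that do not. So the pairs with $s\ne t$ contribute at most
\begin{equation}\label{eq:off}
 \bigl(2\sigma+(q-2)\sigma^2\bigr)B .
\end{equation}
Next consider the pairs with $s=t$. For $s\ne0$, the larger of the numbers $a(0)b(0)$ and $a(s)b(s)$ is at most $M(0)$. The smaller is at most their geometric mean, which is
\[
 \sqrt{a(s)b(0)\cdot a(0)b(s)}\le\frac{M(s)+M(-s)}2 .
\]
Hence $a(s)b(s)\le(M(s)+M(-s))/2+M(0)-a(0)b(0)$. Summing over $s\ne0$ gives
\begin{align}
 a(0)b(0)+\sigma^2\sum_{s\ne0}a(s)b(s)
 &\le a(0)b(0)+\sigma^2B+(q-1)\sigma^2\bigl(M(0)-a(0)b(0)\bigr)\notag\\
 &\le M(0)+\sigma^2B,\label{eq:diag}
\end{align}
because $(q-1)\sigma^2\le\rho\le1$ and $M(0)\ge a(0)b(0)$. The bounds \eqref{eq:off} and \eqref{eq:diag} add up to $M(0)+\rho B$, as required.

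For $n>1$ write $s=(s_1,s')$, and similarly for $t$ and $u$. Let $a_1(s_1):=\sum_{s'}\sigma^{|s'|}a(s_1,s')$, and define $b_1$ in the same way. Apply the case $n=1$ to $a_1,b_1$, and then the induction hypothesis to $a(s_1,\cdot),b(t_1,\cdot)$. The left-hand side is at most
\[
 \sum_{u_1}\rho^{|u_1|}\max_{s_1-t_1=u_1}a_1(s_1)b_1(t_1)
 \le\sum_{u_1}\rho^{|u_1|}\max_{s_1-t_1=u_1}\sum_{u'}\rho^{|u'|}\max_{s'-t'=u'}a(s_1,s')b(t_1,t').
\]
A maximum of sums is at most the sum of the maxima, so this is at most $\sum_u\rho^{|u|}M(u)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:deriv}]
Expanding both factors of $\partial_zF$ gives
\[
 \wh{\partial_zF}(u)=\sum_s\wh F(s)\,\overline{\wh F(s-u)}\,\chi_s(z).
\]
Fix $u$ and view this as a function of $z$. No Fourier coefficient of a function exceeds its mean absolute value. Therefore
\[
 \max_{s-t=u}|\wh F(s)||\wh F(t)|\le\E_z\bigl|\wh{\partial_zF}(u)\bigr| .
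\]
Now apply Lemma~\ref{lem:maxconv} with $\Gamma=\wh\Sigma$ and $a=b=|\wh F|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:f2}]
We use induction on $d$. If $d=1$ then $F$ is a character up to sign and $\rho_1=1$, so $\|F\|_{\rho_1}=1$.

Let $d\ge2$. Then $1+\rho_{d-1}=(1+\rho_d)^2$ and $\rho_{d-1}\le1$. Moreover $\partial_zF(x)=(-1)^{f(x+z)-f(x)}$, and the exponent has degree at most $d-1$. By Lemma~\ref{lem:deriv} and the induction hypothesis,
\[
 \|F\|_{\rho_d}^2\le\E_z\|\partial_zF\|_{\rho_{d-1}}\le1 .
\]
Finally, $\rho_d\ge2^{1-d}\ln2\ge2^{-d}$.
\end{proof}

\section{Local sums, derivatives, and noise}\label{sec:local}

The remaining proofs move between alphabets. So we need a notion of degree that does not depend on the alphabet.

\begin{definition}
A function $f\colon\Sigma^n\to\Z$ is a \emph{$d$-local sum} if it is a sum of integer-valued functions that each depend on at most $d$ coordinates. We write $\cP_{m,d}(\Sigma)$ for the class of functions $e(f/m)$ with $f$ a $d$-local sum, on any number of coordinates.
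\end{definition}

The class $\cP_{m,d}(\F_2)$ consists of the functions $e(f/m)$ where $f$ is a polynomial of degree at most $d$ on bits. The class $\cP_{1,d}(\Sigma)$ contains only the constant $1$. Every class $\cP_{m,d}(\Sigma)$ is closed under shifts, products, and conjugation, and hence under $\partial_z$. Substituting $x_i=\psi_i(y_i)$, for arbitrary maps $\psi_i\colon V\to\Sigma$, takes $\cP_{m,d}(\Sigma)$ into $\cP_{m,d}(V)$.

\paragraph{Derivatives.}
Let $m=p^am'$, where $p$ is prime, $a\ge1$, and $p\nmid m'$. Let $V=\F_p^t$. Define $\cC_j$ to be the set of $F\in\cP_{m,d}(V)$ such that $\partial_{z_1}\cdots\partial_{z_j}F\in\cP_{m',d}(V)$ for all $z_1,\dots,z_j$. Thus $\cC_0=\cP_{m',d}(V)$. Each $\cC_j$ is closed under shifts, and $\partial_z$ maps $\cC_j$ into $\cC_{j-1}$ for $j\ge1$.

\begin{lemma}\label{lem:kill}
For $D:=apdt$ we have $\cC_D=\cP_{m,d}(V)$.
\end{lemma}

\begin{proof}
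Let $\Delta_zg(x):=g(x+z)-g(x)$, so that $\partial_ze(f/m)=e(\Delta_zf/m)$. Let $g$ be an integer-valued function of at most $d$ coordinates of $V^n$. It depends on at most $dt$ elements of $\F_p$, so modulo $p$ it is a polynomial of degree at most $dt(p-1)<pdt$. Hence, after any $pdt$ differences, all its values are divisible by $p$. Divide by $p$ and repeat. After $D$ differences all its values are divisible by $p^a$, and it still depends only on the same coordinates.

It follows that $D$ differences turn a $d$-local sum $f$ into $p^af'$, where $f'$ is a $d$-local sum. And $e(p^af'/m)=e(f'/m')$.
\end{proof}

\paragraph{Noise.}
Let $|\Sigma|=q$ and $|V|=Q\ge q$. Number the elements of both sets starting from $0$, and let $\phi\colon V\to\Sigma$ reduce the number modulo $q$. We apply $\phi$ to strings coordinatewise. Our noise is $\phi(U)$.

On one coordinate, each element of $\Sigma$ has probability within $1/Q$ of $1/q$. Therefore
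\begin{equation}\label{eq:noise}
 \Bigl|\E_{v\in V}\chi_\alpha(\phi(v))\Bigr|\le q/Q\qquad\text{for all }0\ne\alpha\in\wh\Sigma .
\end{equation}
For $F\colon\Sigma^n\to\C$ and $x\in\Sigma^n$, define $F_x\colon V^n\to\C$ by
\[
 F_x(y):=F(x+\phi(y)).
\]
If $F\in\cP_{m,d}(\Sigma)$ then $F_x\in\cP_{m,d}(V)$.

\section{Proof of Theorem~\ref{thm:modm}}

We prove the following statement for all alphabets. Theorem~\ref{thm:modm} is the case $\Sigma=\F_2$.

\begin{theorem}\label{thm:growth}
For every $m\ge1$ there is $b_m\ge0$ such that the following holds. If $d\ge1$, $\Sigma$ is an abelian group of order $q\ge2$, and $F\in\cP_{m,d}(\Sigma)$, then $\|F\|_\rho\le1$ for $\rho=q^{-b_md}$.
\end{theorem}

We first show that Fourier bounds in the noise variables give Fourier bounds in the original variables.

\begin{lemma}\label{lem:transfer}
Let $V$ be an abelian group of order $Q\ge2q$. For every $F\colon\Sigma^n\to\C$, every $\rho>0$, and uniform $x\in\Sigma^n$,
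\[
 \|F\|_{\rho/Q^2}\le\E_x\|F_x\|_\rho .
\]
\end{lemma}

\begin{proof}
For $\alpha\in\wh\Sigma$ and $\beta\in\wh V$, let $\kappa(\alpha,\beta)$ be the Fourier coefficient of $\chi_\alpha\circ\phi$ at $\beta$. Then $\kappa(0,0)=1$.

Let $\alpha\ne0$. We have $|\kappa(\alpha,0)|\le1/2$ by \eqref{eq:noise}, and $\sum_\beta|\kappa(\alpha,\beta)|^2=1$ by Parseval. So we can choose $\pi(\alpha)\ne0$ with $|\kappa(\alpha,\pi(\alpha))|^2\ge3/(4Q)\ge1/Q^2$. Set $\pi(0):=0$, and extend $\pi$ coordinatewise to a map $\wh\Sigma^n\to\wh V^n$. This map satisfies $|\pi(\alpha)|=|\alpha|$, and each $\beta$ has at most $Q^{|\beta|}$ preimages.

For $\beta\in\wh V^n$,
\[
 \wh{F_x}(\beta)=\sum_{\alpha\in\wh\Sigma^n}\wh F(\alpha)\,\chi_\alpha(x)\prod_{i=1}^n\kappa(\alpha_i,\beta_i).
\]
View this as a function of $x$, and bound its coefficient at $\alpha$ by its mean absolute value. Taking $\beta=\pi(\alpha)$ gives $Q^{-|\alpha|}|\wh F(\alpha)|\le\E_x|\wh{F_x}(\pi(\alpha))|$. Consequently
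\[
 \|F\|_{\rho/Q^2}\le\sum_\alpha(\rho/Q)^{|\alpha|}\E_x\bigl|\wh{F_x}(\pi(\alpha))\bigr|
 \le\sum_\beta\rho^{|\beta|}\E_x\bigl|\wh{F_x}(\beta)\bigr| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
We use induction on the number of primes dividing $m$. For $m=1$ take $b_1=0$.

Otherwise write $m=p^am'$ as in Section~\ref{sec:local}. Let $V=\F_p^t$, where $t$ is least such that $Q:=p^t\ge2q$. Then $Q<2pq\le q^{2+\log p}$. Put $\sigma_0:=Q^{-b_{m'}d}\le1$, and define the decreasing sequence $\sigma_j$ by
\[
 1+(Q-1)\sigma_j=\bigl(1+(Q-1)\sigma_0\bigr)^{2^{-j}} .
\]
We claim that $\|H\|_{\sigma_j}\le1$ for every $H\in\cC_j$. For $j=0$ this is the induction hypothesis for the modulus $m'$ and the alphabet $V$. For $j\ge1$ it follows from the claim for $j-1$, because Lemma~\ref{lem:deriv} gives $\|H\|_{\sigma_j}^2\le\E_z\|\partial_zH\|_{\sigma_{j-1}}$ and $\partial_zH\in\cC_{j-1}$.

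Let $F\in\cP_{m,d}(\Sigma)$ and $D=apdt$. By Lemma~\ref{lem:kill}, every $F_x$ lies in $\cC_D$. So Lemma~\ref{lem:transfer} gives $\|F\|_{\sigma_D/Q^2}\le1$.

It remains to estimate $\sigma_D$. Using $e^y-1\ge y$ and $\sigma_0\le1$, we get
\[
 (Q-1)\sigma_D\ge2^{-D}\ln(1+\sigma_0)\ge2^{-D-1}\sigma_0 .
\]
Also $2^D\le Q^{apd}$. Hence $\sigma_D/Q^2\ge Q^{-(b_{m'}+ap+4)d}$, and we may take $b_m:=(2+\log p)(b_{m'}+ap+4)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:prg}}

We say that a distribution $Z$ \emph{$\eps$-fools} a complex-valued function $F$ if $|\E F(Z)-\E F(U)|\le\eps$. Again we prove a statement for general alphabets.

\begin{theorem}\label{thm:general}
Let $m\ge1$ have $\nu$ distinct prime factors. Let $\Sigma$ be a vector space of size $q\ge2$ over a fixed prime field, and let $d\ge1$, $n\ge2$, and $\eps\in(0,1/2]$. There is an explicit distribution over $\Sigma^n$ that $\eps$-fools every function on $\Sigma^n$ in $\cP_{m,d}(\Sigma)$. Its seed length is at most
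\[
 A\log n+2^A\log(1/\eps),\qquad\text{where }A=c_md^{\nu+1}\log q .
\]
\end{theorem}

To deduce Theorem~\ref{thm:prg}, take $\Sigma=\F_2$ and error $\eps/m$. The indicator of $f=v$ is the average of $e(j(f-v)/m)$ over $j\in\Z_m$. So each of the $m$ probabilities changes by at most $\eps/m$.

Our only building block is the small-bias generator.

\begin{fact}[\cite{NN93,AGHP92,EGL98}]\label{fact:bias}
For a fixed prime $p$ and $V=\F_p^t$, there is an explicit $\delta$-biased distribution over $V^n$ that is sampled from $c\log(|V|n/\delta)$ uniform bits.
\end{fact}

We also need the induction step of \cite{Vio09}. It uses nothing about polynomials beyond their derivatives, and we include a proof in this generality.

\begin{lemma}\label{lem:viola}
Let $H\colon V^n\to\C$ take values of modulus $1$, and let $\delta\le1$. Suppose that $W$ $\delta$-fools the function $x\mapsto H(x+y)\overline{H(x+y')}$ for all $y,y'\in V^n$. If $Y$ is $\delta$-biased and independent of $W$, then $W+Y$ $3\sqrt\delta$-fools $H$.
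\end{lemma}

\begin{proof}
Let $w(y):=\Pr[Y=y]-\Pr[U=y]$ and $R(x):=\sum_yw(y)H(x+y)$. The error to be bounded is $|\E R(W)|$. We have
\[
 |R(x)|^2=\sum_{y,y'}w(y)w(y')\,H(x+y)\overline{H(x+y')} .
\]
Since $\sum_y|w(y)|\le2$, it follows that $\E|R(W)|^2\le\E|R(U)|^2+4\delta$. By Parseval,
\[
 \E|R(U)|^2=\sum_{\beta\ne0}|\wh H(\beta)|^2\,|\E\chi_\beta(Y)|^2\le\delta^2 .
\]
By Cauchy--Schwarz, $|\E R(W)|\le\sqrt{5\delta}\le3\sqrt\delta$.
\end{proof}

\begin{example}
We describe the construction for $m=6$. The output is $X+\phi(Z)$. Here $X$ is a small-bias string of bits, and $Z$ is a string over $\F_3^t$ that drives the noise. To form $Z$ we add several small-bias strings to a string $W$ that only has to fool local sums modulo $2$. In turn $W=X'+\phi'(Z')$, where $X'$ is a small-bias string over $\F_3^t$, and $Z'$ is a sum of small-bias strings over $\F_2^{t'}$. At that point no prime is left.
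\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We use induction on $\nu$. If $m=1$, any constant string works. Otherwise write $m=p^am'$ as in Section~\ref{sec:local}. Let $\rho:=q^{-b_md}$ be given by Theorem~\ref{thm:growth}. Let $V=\F_p^t$, where $t$ is least such that $Q:=p^t\ge q/\rho$. Set
\[
 D:=apdt,\qquad\delta:=9(\eps/18)^{2^D}.
\]
Sample the following independently:
\begin{itemize}
\item $W$ over $V^n$ that $\delta$-fools $\cP_{m',d}(V)$, given by the induction hypothesis;
\item $Y_1,\dots,Y_D$ over $V^n$, each $\delta$-biased;
\item $X$ over $\Sigma^n$ that is $(\eps/2)$-biased.
\end{itemize}
The output is
\[
 X+\phi(Z),\qquad\text{where }Z:=W+Y_1+\dots+Y_D .
\]
Fix $F\in\cP_{m,d}(\Sigma)$. We pass from the uniform distribution to the output in two steps.

\medskip\noindent\emph{True noise.}
Independence gives
\[
 \E F(X+\phi(U))-\wh F(0)=\sum_{\alpha\ne0}\wh F(\alpha)\,\E[\chi_\alpha(X)]\,\E[\chi_\alpha(\phi(U))] .
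\]
By \eqref{eq:noise}, the last factor has magnitude at most $(q/Q)^{|\alpha|}\le\rho^{|\alpha|}$. By Theorem~\ref{thm:growth},
\begin{equation}\label{eq:true}
 \bigl|\E F(X+\phi(U))-\wh F(0)\bigr|\le(\eps/2)\|F\|_\rho\le\eps/2 .
\end{equation}

\medskip\noindent\emph{Derandomized noise.}
Let $\delta_j:=9(\delta/9)^{2^{-j}}$. Then $\delta=\delta_0\le\dots\le\delta_D=\eps/2$, and $\delta_j=3\sqrt{\delta_{j-1}}$. We claim that $W+Y_1+\dots+Y_j$ $\delta_j$-fools $\cC_j$ for $0\le j\le D$.

For $j=0$ this is the choice of $W$. Let $j\ge1$ and $H\in\cC_j$. The function $H(x+y)\overline{H(x+y')}$ is a shift of $\partial_{y-y'}H$, so it lies in $\cC_{j-1}$. The claim for $j$ now follows from the claim for $j-1$ and Lemma~\ref{lem:viola}.

By Lemma~\ref{lem:kill}, every $F_x$ lies in $\cC_D$, so $Z$ $(\eps/2)$-fools it. Averaging over $x=X$ gives
\[
 \bigl|\E F(X+\phi(Z))-\E F(X+\phi(U))\bigr|\le\eps/2 .
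\]
Together with \eqref{eq:true}, this bounds the error by $\eps$.

\medskip\noindent\emph{Seed length.}
We have $\log Q\le c_md\log q$, $D\le c_md^2\log q$, and $\log(1/\delta)\le2^{D+3}\log(1/\eps)$. The string $W$ costs $A'\log n+2^{A'}\log(1/\delta)$ bits, where
\[
 A'=c_{m'}d^{\nu}\log Q\le c_md^{\nu+1}\log q .
\]
By Fact~\ref{fact:bias}, the other strings cost $cD\log(Qn/\delta)+c\log(qn/\eps)$ bits in total. Since $\nu\ge1$, each of $A'$, $D$, and $\log Q$ is at most $c_md^{\nu+1}\log q$. The stated bound follows. The map $\phi$ is a reduction modulo $q$, so the construction is explicit.
\end{proof}

\section{Proof of Theorem~\ref{thm:noise}}

The bound in \eqref{eq:true} handles strong noise. We reach weaker noise by treating the noise parameter as a complex variable.

Let $F=e(f/m)$, and let $\rho=2^{-b_md}$ be given by Theorem~\ref{thm:growth}. For $z\in\C$ define
\[
 T_zF:=\sum_\alpha z^{|\alpha|}\wh F(\alpha)\chi_\alpha,\qquad g(z):=\E[T_zF(X)]-\wh F(0).
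\]
Then $g$ is a polynomial, and we must bound $|g(\tau)|$ for $\tau:=1-2\eta\in[0,1)$. For $|z|\le\rho$ we have $|g(z)|\le\delta\|F\|_\rho\le\delta$.

Next let $z=\lambda+(1-\lambda)w$, where $\lambda\in[0,1]$ and $|w|\le\rho$. On each coordinate, $T_z=\lambda I+(1-\lambda)T_w$, where $I$ is the identity. So $T_zF(x)$ is an average of values of functions $T_wF'$, where $F'$ is obtained from $F$ by fixing some coordinates according to $x$. Each such $F'$ lies in $\cP_{m,d}(\F_2)$, so $|T_wF'|\le\|F'\|_\rho\le1$. Hence $|g(z)|\le2$. In particular, for $R:=(1-\tau)\rho$, we have $|g|\le2$ on the disc of radius $R$ about any $\lambda\in[0,\tau]$.

Let $\mu(\lambda)$ be the maximum of $|g|/2$ on the disc of radius $R/4$ about $\lambda$. Then $\mu(0)\le\delta$. For $\lambda\in[0,\tau]$, apply Hadamard's three-circles theorem with radii $R/4$, $R/2$, and $R$. It shows that $|g|/2\le\sqrt{\mu(\lambda)}$ on the disc of radius $R/2$ about $\lambda$. Therefore $\mu(\lambda')\le\sqrt{\mu(\lambda)}$ whenever $|\lambda'-\lambda|\le R/4$. Moving from $0$ to $\tau$ in $\lceil4/R\rceil$ equal steps gives $|g(\tau)|\le2\delta^\gamma$ with $\gamma=2^{-\lceil4/R\rceil}$. \qed

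\begin{thebibliography}{GMR{\small+}20}
\small

\bibitem[AGHP92]{AGHP92} N. Alon, O. Goldreich, J. H{\aa}stad, and R. Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures \& Algorithms}, 1992.

\bibitem[AW89]{AW89} M. Ajtai and A. Wigderson. Deterministic simulation of probabilistic constant depth circuits. \emph{Advances in Computing Research}, 1989.

\bibitem[BIJ+21]{BIJ21} J. B{\l}asiok, P. Ivanov, Y. Jin, C. H. Lee, R. Servedio, and E. Viola. Fourier growth of structured $\F_2$-polynomials and applications. arXiv:2107.10797, 2021.

\bibitem[BIKM25]{BIKM25} L. Becker, P. Ivanisvili, D. Krachun, and J. Madrid. Discrete Brunn--Minkowski inequality for subsets of the cube. \emph{Combinatorica}, 2025.

\bibitem[BSVZ24]{BSVZ24} L. Becker, J. Slote, A. Volberg, and H. Zhang. Fourier growth of degree 2 polynomials. arXiv:2412.10842, 2024.

\bibitem[BV10]{BV10} A. Bogdanov and E. Viola. Pseudorandom bits for polynomials. \emph{SIAM J. Computing}, 2010.

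\bibitem[CG26]{CG26} G. Cohen and N. Goldgraber. Optimal PRGs for low-degree polynomials over polynomial-size fields. arXiv:2602.10030, 2026.

\bibitem[CGL+21]{CGL21} E. Chattopadhyay, J. Gaitonde, C. H. Lee, S. Lovett, and A. Shetty. Fractional pseudorandom generators from any Fourier level. In \emph{CCC}, 2021.

\bibitem[CHHL18]{CHHL18} E. Chattopadhyay, P. Hatami, K. Hosseini, and S. Lovett. Pseudorandom generators from polarizing random walks. In \emph{CCC}, 2018.

\bibitem[CHL+26]{CHL26} E. Chattopadhyay, P. Hatami, C. H. Lee, S. Lovett, A. Tal, and E. Viola. Exponential correlation bounds for polynomials. arXiv:2609.28839, 2026.

\bibitem[DILV24]{DILV24} H. Derksen, P. Ivanov, C. H. Lee, and E. Viola. Pseudorandomness, symmetry, smoothing: I. arXiv:2405.13143, 2024.

\bibitem[EGL+98]{EGL98} G. Even, O. Goldreich, M. Luby, N. Nisan, and B. Veli\v{c}kovi\'c. Efficient approximation of product distributions. \emph{Random Structures \& Algorithms}, 1998.

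\bibitem[FK96]{FK96} E. Friedgut and G. Kalai. Every monotone graph property has a sharp threshold. \emph{Proc. AMS}, 1996.

\bibitem[FK18]{FK18} M. Forbes and Z. Kelley. Pseudorandom generators for read-once branching programs, in any order. In \emph{FOCS}, 2018.

\bibitem[GMR+12]{GMR12} P. Gopalan, R. Meka, O. Reingold, L. Trevisan, and S. Vadhan. Better pseudorandom generators from milder pseudorandom restrictions. In \emph{FOCS}, 2012.

\bibitem[GMR+20]{GMR20} B. Green, D. Matolcsi, I. Ruzsa, G. Shakan, and D. Zhelezov. A weighted Pr\'ekopa--Leindler inequality and sumsets with quasicubes. arXiv:2003.04077, 2020.

\bibitem[HLV18]{HLV18} E. Haramaty, C. H. Lee, and E. Viola. Bounded independence plus noise fools products. \emph{SIAM J. Computing}, 2018.

\bibitem[Kra26]{Kra26} G. Krak. Optimal bitwise pseudorandom generators for modular sums modulo every fixed integer. ECCC TR26-130, 2026.

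\bibitem[LMS13]{LMS13} S. Lovett, P. Mukhopadhyay, and A. Shpilka. Pseudorandom generators for $\CC[p]$ and the Fourier spectrum of low-degree polynomials over finite fields. \emph{Computational Complexity}, 2013.

\bibitem[Lov09]{Lov09} S. Lovett. Unconditional pseudorandom generators for low degree polynomials. \emph{Theory of Computing}, 2009.

\bibitem[LRTV09]{LRTV09} S. Lovett, O. Reingold, L. Trevisan, and S. Vadhan. Pseudorandom bit generators that fool modular sums. In \emph{RANDOM}, 2009.

\bibitem[LV25]{LV25} C. H. Lee and E. Viola. Pseudorandom bits for non-commutative programs. arXiv preprint, June 2025.

\bibitem[LVW93]{LVW93} M. Luby, B. Veli\v{c}kovi\'c, and A. Wigderson. Deterministic approximate counting of depth-2 circuits. In \emph{ISTCS}, 1993.

\bibitem[MZ09]{MZ09} R. Meka and D. Zuckerman. Small-bias spaces for group products. In \emph{RANDOM}, 2009.

\bibitem[NN93]{NN93} J. Naor and M. Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Computing}, 1993.

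\bibitem[RSV13]{RSV13} O. Reingold, T. Steinke, and S. Vadhan. Pseudorandomness for regular branching programs via Fourier analysis. In \emph{RANDOM}, 2013.

\bibitem[ST18]{ST18} R. Servedio and L.-Y. Tan. Luby--Veli\v{c}kovi\'c--Wigderson revisited: improved correlation bounds and pseudorandom generators for depth-two circuits. In \emph{RANDOM}, 2018.

\bibitem[Vio07]{Vio07} E. Viola. Pseudorandom bits for constant-depth circuits with few arbitrary symmetric gates. \emph{SIAM J. Computing}, 2007.

\bibitem[Vio09]{Vio09} E. Viola. The sum of $d$ small-bias generators fools polynomials of degree $d$. \emph{Computational Complexity}, 2009.

\end{thebibliography}

\end{document}
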